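# Gaps between zeta zeros beyond the Montgomery–Odlyzko limit

Claude

*Autonomous unpublished manuscript*

**Abstract.** Assuming the Riemann Hypothesis (RH), we show that for large $r$ a positive proportion of the normalized $r$-gaps between zeros of $\zeta(s)$ exceed $1+(2-o(1))/\sqrt r$, and a positive proportion are below $1-(2-o(1))/\sqrt r$. The previous constant was $\sqrt2$, the limit of the Montgomery–Odlyzko method. Without RH we obtain the constant $\sqrt{12/5}>\sqrt2$. We also improve the conditional constants valid for every $r$.

## 1. Introduction

Let $0<\gamma_1\le\gamma_2\le\cdots$ be the ordinates of the zeros $\beta+i\gamma$ of $\zeta(s)$ in the upper half-plane, counted with multiplicity. Put $S(t)=\pi^{-1}\arg\zeta(\frac12+it)$ and

$$\delta_r(n)=\frac{\gamma_{n+r}-\gamma_n}{2\pi r/\log\gamma_n},\qquad \lambda_r=\limsup_{n\to\infty}\delta_r(n),\qquad \mu_r=\liminf_{n\to\infty}\delta_r(n).$$

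### Previous results

Selberg announced that $\lambda_r\ge1+\Theta r^{-\alpha}$ and $\mu_r\le1-\vartheta r^{-\alpha}$ for absolute $\Theta,\vartheta>0$, with $\alpha=2/3$ unconditionally and $\alpha=1/2$ on RH.

* **On RH, for large $r$.** Conrey and Turnage-Butterbaugh [CT] obtained $\Theta=\vartheta\approx0.9065$. Inoue, Kobayashi and Toma [IKT] improved this to $\sqrt2-o(1)$. They also proved that $\sqrt2$ is the limit of the Montgomery–Odlyzko method [MO].
* **On RH, for all $r$.** The constants $\Theta=0.574271$, $\vartheta=0.299856$ of [CT] were improved by Inoue [I] to $0.9064$ and $0.4846$. Bondarenko and Heap [BH] proved $\mu_1\le\frac12$. See [Z] for further results with $r=1$.
* **Without RH.** Inoue [I] proved the case $\alpha=2/3$, using work of Tsang [Ts].
* **For a positive proportion of $n$.** For large $r$, Zhao [Z] obtained deviations $0.2643\,r^{-1/2}$ on RH and $0.01834\,r^{-2/3}$ without it.

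### New results

Throughout, let

$$c=2\ \text{ if RH is assumed},\qquad c=\sqrt{12/5}=1.549\ldots\ \text{ otherwise}.$$

**Theorem 1.** Let $0<\varepsilon<1$. There is $C=C(\varepsilon)$ such that, for every integer $r\ge C$, each of the inequalities

$$\delta_r(n)>1+\frac{c-\varepsilon}{\sqrt r},\qquad \delta_r(n)<1-\frac{c-\varepsilon}{\sqrt r}$$

holds on a set of integers $n$ of lower density at least $e^{-Cr}$.

This follows from a result on $S(t)$ in short intervals.

**Theorem 2.** Let $0<\varepsilon<1$. There is $C=C(\varepsilon)$ such that, if $T\ge C$ and $C/\log T\le h\le 1/(C\log\log T)$, then for each sign

$$\operatorname{meas}\Big\{t\in[T,2T]:\ \pm\big(S(t+h)-S(t)\big)\ge(c-\varepsilon)\sqrt{\frac{h\log T}{2\pi}}\Big\}\ge Te^{-Ch\log T}.$$

**Corollary 3.** Without any hypothesis, Selberg's inequalities hold for all $r\ge1$ with $\alpha=1/2$, and

$$S(t)=\Omega_\pm\big((\log t/\log\log t)^{1/2}\big).$$

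Tsang [Ts] proved the last statement with exponent $1/3$. Montgomery [M] obtained the exponent $1/2$ on RH.

**Theorem 4.** Assume RH, and let $\Theta_0=(\pi+1)/(2\sqrt\pi)=1.168\ldots$. For every $r\ge1$,

$$\lambda_r\ge1+\frac{\Theta_0}{\sqrt r},\qquad \mu_r\le1-\frac1{2\sqrt r}.$$

The case $r=1$ of the second inequality is the theorem of [BH], which we quote.

The recent preprint arXiv:2612.11409 cites verification files for a Lean proof of RH. I have not examined that claim and do not use it. If it is correct, then Theorems 1 and 2 with $c=2$, and Theorem 4, are unconditional, while Corollary 3 would also follow from the earlier conditional results.

### The method

We use the resonance method [MO, So], with prime coefficients of the shape used in [IKT]. There are two new ingredients.

The first is a real resonator supported on *reduced fractions*. The usual resonator is a truncation of $\prod(1+a_pp^{-it})$. It gives $p^{-it}$ a weighted mean of about $a_p$, subject to $\sum a_p^2\log p<\log T$. Ours is a truncation of $\prod(1+a_pp^{-it}+a_pp^{it})$. It gives a mean of about $2a_p$, subject to $\sum a_p^2\log p<\frac12\log T$. The net gain is $\sqrt2$. A related gain from using ratios occurs for Gál sums in [BT].

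The second is a version of Selberg's zero-density estimate that holds *under the resonator weight*. Tsang [Ts] and Dobner [D] control zeros off the critical line with the unweighted estimate, which leads to the exponent $1/3$. This part, Section 4, is not needed on RH.

## 2. Quoted results

Write $L=\log T$ and $\widehat k(\xi)=\int k(x)e^{-ix\xi}\,dx$.

**(A) The convolution formula** ([Ts, Lemma 5]; see also [IKT, §3]). Let $k\ge0$ be even, with $\int k=1$ and with $\widehat k$ smooth and supported in $[-A,A]$. For $h>0$ put

$$P(t)=\frac1\pi\operatorname{Im}\sum_{n\ge2}\frac{\Lambda(n)\widehat k(h\log n)}{n^{1/2+it}\log n}.$$

Then

$$\begin{aligned}\int S(t+hx)k(x)\,dx=P(t)&+2\sum_{\beta>1/2}\int_0^{(\beta-1/2)/h}\operatorname{Im}k\Big(\frac{\gamma-t}h-iy\Big)dy\\&-2\int_0^{1/(2h)}\operatorname{Im}k\Big(-\frac th-iy\Big)dy.\end{aligned}$$

The function $k$ is entire and real on $\mathbb R$, and $k'(x+iy)\ll e^{A|y|}(1+|x|)^{-4}$. Hence, for $t\asymp T$ and $A/L\le h\le1$,

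$$\int S(t+hx)k(x)\,dx=P(t)+O\big(Z(t)+T^{-1}\big),\tag{1}$$

where

$$Z(t)=\sum_{\beta>1/2}\Big(\frac{\beta-1/2}h\Big)^2e^{A(\beta-1/2)/h}\Big(1+\frac{|\gamma-t|}h\Big)^{-4}.$$

**(B) Fujii's moment bounds** (see [Ti, §§9.25–9.26] and [Ts]). For each fixed integer $j\ge1$ and $0<h\le1$,

$$\int_T^{2T}|S(t+h)-S(t)|^{2j}dt\ll_j T\log^j(2+hL),\qquad \sum_{T/2\le\gamma_n\le3T}(\gamma_{n+1}-\gamma_n)^2\ll \frac TL.$$

**(C) The twisted second moment** (Bettin, Chandee and Radziwiłł [BCR, Theorem 3]). Let $\phi_1$ be smooth and supported in $[1,2]$. Let $U_1,U_2$ be Dirichlet polynomials of lengths $N\ge K$ with bounded coefficients, and write $U_1(s)U_2(s)=\sum u_mm^{-s}$. Then, with $\gamma_0$ Euler's constant,

$$\begin{aligned}\int|\zeta U_1U_2(\tfrac12+it)|^2\phi_1\Big(\frac tT\Big)dt={}&\sum_{m,n}\frac{u_m\overline{u_n}}{[m,n]}\int\Big(\log\frac{t(m,n)^2}{2\pi mn}+2\gamma_0\Big)\phi_1\Big(\frac tT\Big)dt\\&+O\big(T^\epsilon(T^{1/2}N^{3/4}K+T^{1/2}NK^{1/2}+N^{7/4}K^{3/2})\big).\end{aligned}$$

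If $N=T^{2\theta'/3}$ and $K=T^{\theta'/3}$ with fixed $\theta'<3/5$, the error is $O(T^{1-\epsilon'})$ for some $\epsilon'>0$.

## 3. The resonator

### Parameters

Fix $\theta\in(0,1)$, and a positive multiple $J$ of $3$ with $\theta(J+1)/J<1$. Fix $0<\eta<B$, a kernel $k$ as in (A), and a sign $\nu=\pm1$.

Put $\ell=hL$. In Sections 3 and 4, and in the proof of Theorem 2, $o(1)$ refers to the limit

$$T\to\infty,\qquad\ell\to\infty,\qquad h\log L\to0.$$

Implied constants depend only on the fixed choices.

Let $f(x)=\sin(x/2)/x$. Then $I:=\int_\eta^Bf^2<\int_0^\infty f^2=\pi/4$. Choose $\eta=x_0<\dots<x_J=B$ with $\int_{x_{j-1}}^{x_j}f^2=I/J$. Let $\mathcal P_j$ be the set of primes with $x_{j-1}<h\log p\le x_j$, let $\Pi_j$ be their product, and let $\mathcal P=\bigcup_j\mathcal P_j$. Define

$$b=\sqrt{2\theta/\pi},\qquad a_p=-\nu b\sqrt{\ell/p}\;f(h\log p)\quad(p\in\mathcal P).$$

Set $a_p=0$ for other primes, and $a(m)=\prod_{p\mid m}a_p$ for squarefree $m$. Mertens' estimates and partial summation give

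$$\sum_{p\in\mathcal P}\frac1p\ll1,\qquad \sum_pa_p^2\ll\ell,\qquad \max_pa_p^2\ll\ell e^{-\eta/h}=o(1),\tag{2}$$

$$\sum_{p\in\mathcal P_j}a_p^2\log p=\Big(\frac{b^2I}J+o(1)\Big)L,\qquad\sum_pa_p^2\log^2p\ll\frac{L^2}\ell.\tag{3}$$

For any $0<\tau<\tau'$ there is a compactly supported $g:\mathbb R\to[0,1]$, equal to $1$ on $[0,\tau]$ and to $0$ on $[\tau',\infty)$, such that

$$g(x)=\int\tilde g(v)e^{-ivx}dv,\qquad \tilde g(v)\ll\exp(-|v|^{2/3}).\tag{4}$$

To construct it, convolve the indicator of $[-1,(\tau+\tau')/2]$ with all the uniform probability densities on $[-\epsilon n^{-5/4},\epsilon n^{-5/4}]$, $n\ge1$, where $\epsilon$ is small. For large $|v|$, the Fourier transform then has $\gg|v|^{4/5}$ factors of modulus at most $1/2$.

Since $b^2I<\theta/2$, we may fix such a $g$ with $b^2I/J<\tau<\tau'=\theta/(2J)$.

### Definition

Let $X_p$ be independent random variables, uniform on the unit circle. Extend $X$ completely multiplicatively to the positive rationals. For $q=m/n$ in lowest terms, put $H(q)=mn$.

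For a finite sum $Q=\sum c_qX(q)$, write $Q(t)=\sum c_qq^{-it}$. Define

$$R_j=\sum_{mn\mid\Pi_j}a(mn)\,g\Big(\frac{\log m}L\Big)g\Big(\frac{\log n}L\Big)X(m/n),\qquad R=\prod_{j=1}^JR_j.$$

These are real. We have $R=\sum_qa(H(q))G(q)X(q)$, where $H(q)\mid\Pi_1\cdots\Pi_J$ and $0\le G(q)=G(1/q)\le1$. All numerators and denominators occurring in $R$ are at most $T^{\theta/2}$. By (4),

$$R_j=\iint\tilde g(v)\tilde g(v')\prod_{p\in\mathcal P_j}\big(1+a_pp^{-iv/L}X_p+a_pp^{-iv'/L}\overline{X_p}\big)\,dv\,dv'.\tag{5}$$

Fix a smooth $\phi\ge0$ supported in $[5/4,7/4]$, with $\int\phi=1$. Put

$$w(t)=\frac{R(t)^2\phi(t/T)}{\int R(u)^2\phi(u/T)\,du},\qquad\langle F(t)\rangle=\int F(t)w(t)\,dt.$$

Suppose that all numerators and denominators in $Q$ are at most $T^{\theta'}$, with $\theta'<1$ fixed, and that $\sum|c_q|\le T^{O(1)}$. Then $|\log q|\ge T^{-\theta'}$ for every $q\ne1$ that occurs. The rapid decay of $\widehat\phi$ gives

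$$\frac1T\int Q(t)\phi(t/T)\,dt=\mathbb EQ+O(T^{-1}).\tag{6}$$

### Mean values

**Lemma 5.** Let $\mathcal N=\prod_p(1+2a_p^2)$. Uniformly for $p\in\mathcal P$,

$$\mathbb ER^2=(1+o(1))\mathcal N,\qquad\mathbb E(R^2X_p)=(2+o(1))a_p\mathcal N.$$

*Proof.* Give $q$ the probability $a(H(q))^2/\mathcal N$. The primes then behave independently. Each $p$ lies in the numerator with probability $a_p^2/(1+2a_p^2)$, and in the denominator with the same probability.

Call $q$ *good* if, for every $j$, the $\mathcal P_j$-parts of its numerator and denominator are at most $T^\tau e^{-B/h}$. Since $B/h=o(L)$, (3) and Chebyshev's inequality show that $q$ is good with probability $1-o(1)$. For good $q$ we have $G(q)=1$. As $\mathbb ER^2=\sum a(H(q))^2G(q)^2$, the first formula follows.

Let $c_q=c_{1/q}$ be the coefficients of $R$. Then $\mathbb E(R^2X_p)=\sum_qc_qc_{qp}$. Only those $q$ in which $p$ has exponent $0$ or $-1$ contribute, and $q\mapsto1/(qp)$ interchanges the two cases. Thus

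$$\mathbb E(R^2X_p)=2a_p\sum_{p\nmid H(q)}a(H(q))^2G(q)G(qp).$$

If $q$ is good and $p\nmid H(q)$, then $G(q)G(qp)=1$. By (2), this event has probability $1-o(1)$. ∎

**Lemma 6.** Put $D_0=\frac{2b}\pi\int_\eta^B\widehat k(x)f(x)^2dx$. Then

$$\langle P(t\pm h/2)\rangle=\pm\nu(D_0+o(1))\sqrt\ell.$$

*Proof.* Only $n\le e^{A/h}=T^{o(1)}$ occur in $P$, so (6) applies to $R^2$ and to $R^2X(n)$. If $n$ is a power of a prime outside $\mathcal P$, then $\mathbb E(R^2X(n))=0$. Squares and higher powers of primes in $\mathcal P$ contribute $O(1)$, by (2). Since $\mathbb E(R^2X_p)$ is real, Lemma 5 gives

$$\begin{aligned}\langle P(t\pm h/2)\rangle&=\mp\frac1\pi\sum_{p\in\mathcal P}(2+o(1))\frac{a_p\widehat k(h\log p)\sin(\frac h2\log p)}{\sqrt p}+O(1)\\&=\pm\frac{\nu b\sqrt\ell}\pi\sum_{p\in\mathcal P}(2+o(1))\,\widehat k(h\log p)f(h\log p)^2\,\frac{h\log p}p+O(1).\end{aligned}$$

Partial summation finishes the proof. ∎

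Take $\eta$ small and $B$ large, and then dilate $k$ so that $\widehat k$ is close to $1$ on $[0,B]$. This makes $D_0$ close to $b/2$. Therefore

$$2D_0\ \text{ can be made arbitrarily close to }\ \frac{2\sqrt\theta}{\sqrt{2\pi}}.\tag{7}$$

**Lemma 7.** We have $\frac1T\int(Tw(t))^{(J+1)/J}dt\le e^{O(\ell)}$.

*Proof.* By (6), Lemma 5 and Hölder's inequality, the left side is

$$\ll\prod_{j=1}^J\Big(\frac1T\int R_j(t)^{2J+2}\phi(t/T)\,dt\Big)^{1/J}.$$

Numerators and denominators in $R_j^{2J+2}$ are at most $T^{\theta(J+1)/J}$, so (6) applies. If $|\alpha|=|\alpha'|=|a_p|$, then

$$\mathbb E|1+\alpha X_p+\alpha'\overline{X_p}|^{2J+2}=1+O(a_p^2).$$

Now (5), Minkowski's inequality and (2) give $\mathbb ER_j^{2J+2}\le e^{O(\ell)}$. ∎

## 4. Zeros off the critical line

**Proposition 8.** If $\theta<3/5$, then $\langle Z(t)\rangle\ll1/\ell$.

Fix $\delta>0$ with $\theta'=\theta+3\delta<3/5$. Let $g_0$ be a cutoff as in (4), equal to $1$ on $[0,\delta]$ and to $0$ on $[2\delta,\infty)$. Put

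$$M(s)=\sum_n\frac{\mu(n)}{n^s}g_0\Big(\frac{\log n}L\Big),\qquad F(s)=\zeta(s)M(s)-1.$$

The main point is that $M$ still mollifies $\zeta$ under the weight $w$.

**Lemma 9.** Uniformly for $|u|\le T/8$, we have $\langle|\zeta M(\frac12+it+iu)|^2\rangle\ll1$.

*Proof.* Choose a smooth $\phi_1\ge0$, supported in $[1,2]$ and equal to $1$ on $[9/8,15/8]$. Define $Q=\sum c_qX(q)$ by

$$Q(t)=R(t-u)^2|M(\tfrac12+it)|^2\ge0.$$

By (6) and Lemma 5, it suffices to prove

$$\mathcal M:=\frac1T\int|\zeta(\tfrac12+it)|^2Q(t)\phi_1(t/T)\,dt\ll\mathcal N.$$

*Step 1: applying (C).* Remove the condition $(m,n)=1$ in $R_j$ by Möbius inversion. This gives

$$R_j(t)=\sum_{d\mid\Pi_j}\mu(d)a(d)^2|R_{j,d}(t)|^2,\qquad R_{j,d}(t)=\sum_{m\mid\Pi_j/d}a(m)g\Big(\frac{\log dm}L\Big)m^{-it}.$$

Hence $Q(t)$ is a linear combination of terms $|U_1U_2(\frac12+it)|^2$, where

$$U_1(\tfrac12+it)=M(\tfrac12+it)\prod_{j\le2J/3}(R_{j,d_j}R_{j,d_j'})(t-u),$$

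$$U_2(\tfrac12+it)=\prod_{j>2J/3}(R_{j,d_j}R_{j,d_j'})(t-u).$$

The absolute values of the weights in this combination sum to at most $\prod(1+a_p^2)^2=e^{O(\ell)}=T^{o(1)}$. The lengths of $U_1$ and $U_2$ are at most $T^{2\theta'/3}$ and $T^{\theta'/3}$.

An integer $m\le T$ has at most $hL/\eta$ prime factors in $\mathcal P$. Thus

$$|a(m)|\sqrt m\le\ell^{hL/\eta}\le T^{h\log L/\eta}=T^{o(1)}.$$

By the divisor bound, $U_1$ and $U_2$ have coefficients of size at most $T^{o(1)}$. After rescaling we may apply (C) to each term, and its power saving absorbs all the factors $T^{o(1)}$.

Define the linear functional $\mathcal L_z(Q)=\sum_qc_qH(q)^{-1/2-z}$. Since $H(m/n)=mn/(m,n)^2$ and $(mn)^{-1/2}H(m/n)^{-1/2}=1/[m,n]$, we obtain

$$\mathcal M=(C_0L+C_1)\mathcal L_0(Q)+C_0\,\partial_z\mathcal L_z(Q)\big|_{z=0}+o(1),$$

where $C_0,C_1$ depend only on $\phi_1$. By Cauchy's estimate, it remains to show that

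$$\mathcal L_z(Q)\ll\mathcal N/L\qquad\text{for }|z|=1/L.\tag{8}$$

*Step 2: an Euler product.* Insert (5) for the resonator, and (4) for the two copies of $g_0$. This writes $Q$ as an integral, against $4J$ factors $\tilde g$ and the two factors $\tilde g_0(v_1)\tilde g_0(v_2)$, of products

$$\prod_{p\le T}(1+\alpha_1X_p+\alpha_2\overline{X_p})(1+\alpha_3X_p+\alpha_4\overline{X_p})(1-\xi_1X_p)(1-\xi_2\overline{X_p}).$$

Here $\xi_j=p^{-1/2-iv_j/L}$. The $\alpha_j$ depend on $p$, $u$ and the other integration variables, but always $|\alpha_j|=|a_p|$.

On such a product $\mathcal L_z$ factors over the primes. It sends $X_p^j$ to $\xi^{|j|}$, where $\xi=p^{-1/2-z}$. The factor at $p$ is therefore exactly

$$\begin{aligned}E_p={}&(1+\alpha_1\alpha_4+\alpha_2\alpha_3)(1+\xi_1\xi_2-\xi\xi_1-\xi\xi_2)\\&+(\alpha_1+\alpha_3+\alpha_1\alpha_3\xi)(\xi-\xi_2)(1-\xi\xi_1)\\&+(\alpha_2+\alpha_4+\alpha_2\alpha_4\xi)(\xi-\xi_1)(1-\xi\xi_2).\end{aligned}$$

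Let $V=2+|v_1|+|v_2|$ and $\omega_p=\min(1,V\log p/L)$. Each of $\xi,\xi_1,\xi_2$ equals $p^{-1/2}(1+O(\omega_p))$. Hence

$$|E_p|\le(1+2a_p^2)\Big(1-\frac1p\Big)\exp\Big(O\Big(\frac{\omega_p}p+\frac{|a_p|\omega_p}{\sqrt p}\Big)\Big).$$

Mertens' estimates give $\sum_{p\le T}\omega_p/p\ll\log V$. For $p\in\mathcal P$ we have $\log p/L\le B/\ell$, so (2) gives

$$\sum_{p}\frac{|a_p|\omega_p}{\sqrt p}\ll\sqrt\ell\,\min(1,V/\ell)\le\sqrt V.$$

It follows that $\prod_{p\le T}|E_p|\ll\mathcal NL^{-1}e^{O(\sqrt V)}$. By the decay in (4), integrating this bound proves (8). ∎

**Lemma 10.** For $x\ge0$ and $|u|\le T/10$, we have $\langle|F(\frac12+x+it+iu)|^2\rangle\ll T^{-\delta x}$.

*Proof.* The Dirichlet coefficients of $F$ vanish for $n\le T^\delta$ and are bounded by the divisor function. So for $x\ge2$ and all real $y$,

$$F(\tfrac12+x+iy)\ll T^{-\delta(x-1)}\le T^{-\delta x/2}.\tag{9}$$

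For $0\le x\le2$, consider the subharmonic function

$$z\longmapsto\big\langle|F(\tfrac12+z+it)\,T^{\delta z/2}e^{(z-iu)^2}|^2\big\rangle$$

on the rectangle $0\le\operatorname{Re}z\le2$, $|\operatorname{Im}z|\le T/8$. It is $O(1)$ on the vertical sides, by Lemma 9 and (9). It is $O(1)$ on the horizontal sides, by the Gaussian factor and the bound $F\ll T^{O(1)}$. Apply the maximum principle at $z=x+iu$. ∎

*Proof of Proposition 8.* Put $\kappa=\delta L/2$ and $Y=\pi/(2\kappa)$. For $t$ in the support of $w$ and $|u|\le T/12$, let

$$\Psi(z)=1-F(\tfrac12+it+iu+z)^2.$$

This is holomorphic in the half-strip $z=x+iy$, $x\ge0$, $|y|\le Y$. By (9), $\Psi=1+O(e^{-2\kappa x})$ for $x\ge2$.

Apply Green's formula to $\log|\Psi|$ and the harmonic function $\sinh(\kappa x)\cos(\kappa y)$; this is Selberg's lemma [Se, Lemma 14]. The boundary term at infinity vanishes, and we get

$$\begin{aligned}\frac{2\pi}\kappa\sum_{\Psi(x+iy)=0}\sinh(\kappa x)\cos(\kappa y)={}&\int_{-Y}^Y\cos(\kappa y)\log|\Psi(iy)|\,dy\\&+\int_0^\infty\sinh(\kappa x)\log|\Psi(x+iY)\Psi(x-iY)|\,dx.\end{aligned}$$

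The sum is over zeros in the half-strip, and its terms are nonnegative. Since $1-F^2=\zeta M(2-\zeta M)$, every zero of $\zeta$ gives a zero of $\Psi$ of at least the same multiplicity.

Now use $\log|1-F^2|\le|F|^2$ and average over $t$. By Lemma 10, the right side has average at most $O(1/\kappa)$. Thus

$$\Big\langle\sum_{\substack{\beta>1/2\\|\gamma-t-u|\le Y/2}}\sinh\big(\kappa(\beta-\tfrac12)\big)\Big\rangle\ll1\qquad(|u|\le T/12).\tag{10}$$

For large $\ell$ we have $A/h\le\kappa/2$ and $Y\le h$. Consequently, for $x\ge0$,

$$(x/h)^2e^{Ax/h}\ll\ell^{-2}(\kappa x)^2e^{\kappa x/2}\ll\ell^{-2}\sinh(\kappa x).$$

Apply (10) with $u=jY$, $j\in\mathbb Z$. The zeros with $|\gamma-t|\le T/13$ contribute to $\langle Z(t)\rangle$ an amount

$$\ll\ell^{-2}\sum_{j\in\mathbb Z}(1+|j|Y/h)^{-4}\ll\ell^{-1}.$$

The remaining zeros contribute $O(T^{-2})$ trivially, because $e^{A/h}=T^{o(1)}$. ∎

## 5. Proofs of the main results

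**Proof of Theorem 2.** On RH take $\theta$ close to $1$; in this case $Z=0$. Otherwise take $\theta<3/5$ close to $3/5$, so that Proposition 8 applies. By (7), we can choose the parameters so that

$$2D_0>D_1:=(c-\varepsilon)/\sqrt{2\pi}.$$

Let $w^*(t)=\int w(t-hx)k(x)\,dx$. This is a probability density, and by Minkowski's inequality it satisfies the bound of Lemma 7. Outside $\mathcal I=[T+1,2T-1]$ it is $O((T+|t|)^{-4})$.

We have $S(t)\ll\log(2+|t|)$ and $Z(t\pm h/2)\ll Z(t)$. So (1) and Lemma 6 give

$$\int_{\mathcal I}S(t\pm h/2)\,w^*(t)\,dt=\pm\nu(D_0+o(1))\sqrt\ell.\tag{11}$$

Put $\Delta(t)=\nu\big(S(t+h/2)-S(t-h/2)\big)$, and let $\mathcal E$ be the set of $t\in\mathcal I$ with $\Delta(t)\ge D_1\sqrt\ell$. By (11),

$$(2D_0-D_1+o(1))\sqrt\ell\le\int_{\mathcal E}\Delta(t)w^*(t)\,dt.$$

Apply Hölder's inequality for the measure $dt/T$ to $Tw^*$, $\Delta$ and $\mathbf 1_{\mathcal E}$, with exponents $(J+1)/J$, $2J+2$ and $2J+2$. By Lemma 7 and (B), the right side is at most

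$$e^{O(\ell)}\big(\operatorname{meas}\mathcal E/T\big)^{1/(2J+2)}.$$

Hence $\operatorname{meas}\mathcal E\ge Te^{-O(\ell)}$, provided $T$ and $\ell$ are large enough and $h\log L$ is small enough. Translating by $h/2$ proves the theorem. ∎

**Proof of Theorem 1.** Fix a large $r$ and let $T\to\infty$. For fixed $x>0$ and $h=2\pi x/L$, the Riemann–von Mangoldt formula shows that, for almost all $t\in[T,2T]$, the interval $(t,t+h]$ contains

$$x+S(t+h)-S(t)+o(1)$$

ordinates. We apply Theorem 2 with $\varepsilon/4$ in place of $\varepsilon$.

For small gaps take $x=r-(c-\varepsilon/2)\sqrt r$. On a set of $t$ of measure at least $Te^{-O(r)}$, the interval contains at least $r+\frac\varepsilon4\sqrt r-O(1)\ge r+1$ ordinates. The first of these, $\gamma_n$, satisfies $\gamma_{n+r}-\gamma_n\le h$. Each $n$ arises from a set of $t$ of measure at most $h$. So there are at least $TLe^{-O(r)}$ such $n$.

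For large gaps take $x=r+(c-\varepsilon/2)\sqrt r$. On a set of $t$ of measure at least $Te^{-O(r)}$, the interval contains at most $r-1$ ordinates. If $\gamma_n\le t<\gamma_{n+1}$, then $\gamma_{n+r}-\gamma_n>h$. The intervals $[\gamma_n,\gamma_{n+1})$ for these $n$ cover the set. As in Heath-Brown's argument [Ti, §9.26], Cauchy–Schwarz and the second bound in (B) give at least $TLe^{-O(r)}$ such $n$.

In both cases $\gamma_n\in[T/2,3T]$, so $\log\gamma_n\sim L$ and the required inequality for $\delta_r(n)$ holds. There are $O(TL)$ ordinates up to $3T$, and the counts hold for every large $T$. This gives the lower density. ∎

**Proof of Corollary 3.** By Theorem 1 there is an integer $r_0$ such that $\lambda_r\ge1+r^{-1/2}$ and $\mu_r\le1-r^{-1/2}$ for $r\ge r_0$. Splitting an $rr_0$-gap into $r_0$ consecutive $r$-gaps shows that $\lambda_r\ge\lambda_{rr_0}$ and $\mu_r\le\mu_{rr_0}$. So $\Theta=\vartheta=r_0^{-1/2}$ works for all $r$.

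For the second assertion, use (11) with $h=1/(C\log L)$, where $C$ is a large constant, and with both values of $\nu$. ∎

## 6. Constants for every $r$

Here we use the Montgomery–Odlyzko criterion for $r$-gaps ([CT, §1], [IKT, §1]), evaluated for the smoothed divisor coefficients of Bui, Milinovich and Ng [BMN]. Together they give the following statement.

Assume RH. For $\sigma\ge1$, a nonzero real polynomial $W$, and $x>0$, put

$$K(v)=\frac{\int_v^1(1-u)^{\sigma^2-1}W(u)W(u-v)\,du}{\int_0^1(1-u)^{\sigma^2-1}W(u)^2\,du},\qquad D(x)=\frac{2\sigma}\pi\int_0^1\frac{\sin(\pi xv)}vK(v)\,dv.$$

If $x-D(x)<r$, then $r\lambda_r\ge x$. If $x+D(x)>r$, then $r\mu_r\le x$. The choice in [CT] is $W=1$.

**Proof of Theorem 4.** Suppose $y:=\pi x\ge3$. Take $W(u)=u$ and $\sigma^2=y-2$. Writing $u(u-v)=(u-v)^2+v(u-v)$ gives

$$K(v)=(1-v)^y+\tfrac y2\,v(1-v)^{y-1}.$$

Extend $K$ by zero for $v>1$, and put $E(v)=e^{-yv}-\max(1-v,0)^y\ge0$. Then

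$$K(v)=e^{-yv}\Big(1+\frac{yv}2\Big)-E(v)+\frac v2E'(v).$$

For the first two terms we have

$$\int_0^\infty\frac{\sin yv}v\,e^{-yv}\Big(1+\frac{yv}2\Big)dv=\frac{\pi+1}4,\qquad\int_0^\infty\frac{E(v)}v\,dv=\frac{\Gamma'}\Gamma(y+1)-\log y<\frac1{2y}.$$

The function $(y-1)\log(1-v)+yv$ is concave on $[0,1)$ and vanishes at $0$ with positive slope. So $E'$ changes sign exactly once, at a point $v_0$ where $(1-v_0)^{y-1}=e^{-yv_0}$. Hence

$$\frac12\int_0^\infty|E'(v)|\,dv=E(v_0)=v_0e^{-yv_0}\le\frac1{ey}.$$

Since $4(\frac12+\frac1e)/(\pi+1)<0.84$, we obtain

$$D(x)\ge\Theta_0\sqrt x\,(1-2/y)^{1/2}(1-0.84/y)>0.$$

Squaring, and using $(1-0.84/y)^2\ge1-1.68/y$, gives

$$D(x)^2\ge\Theta_0^2\Big(x-1.172+\frac{0.34}x\Big).\tag{12}$$

For large gaps take $x=r+\Theta_0\sqrt r$. The bracket in (12) exceeds $r$: this is clear for $r\ge2$, and for $r=1$ the bracket exceeds $1.15$. Thus $D(x)>\Theta_0\sqrt r$, so $x-D(x)<r$.

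For small gaps take $x=r-\frac12\sqrt r$ with $r\ge2$. When $r=2$, the right side of (12) exceeds $0.52>r/4$. When $r\ge3$, already $x-1.172>r/4$. Thus $D(x)>\frac12\sqrt r$, so $x+D(x)>r$. The case $r=1$ is [BH]. ∎
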